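\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator*{\avg}{avg}

\title[Metrics Induced by Closed $G_2$-Structures]{Rigidity of the Metrics Induced by Closed $G_2$-Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth metric which is a limit in $C^0$, or merely in $L^{3/2}$, of metrics induced by closed $G_2$-structures is itself induced by a smooth closed $G_2$-structure. No curvature or torsion bound is assumed. The exponent is sharp: for $p<3/2$, these metrics are $L^p$-dense among all metrics on any manifold which has one. The main tool is a geometric rigidity estimate for closed $3$-forms. We also show that upper bounds on the Ricci curvature of these metrics pass to $C^0$ limits, so Lohkamp's density theorem for negative Ricci curvature fails for closed $G_2$-structures, even locally.
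\end{abstract}
\maketitle

\section{Introduction}

A closed $G_2$-structure $\vp$ on a $7$-manifold $M$ determines a Riemannian metric $g_\vp$. We call the metrics obtained in this way \emph{closed $G_2$-metrics}. They are the usual starting point for constructing compact manifolds with holonomy $G_2$, and it is a basic problem to understand which metrics they are.

The known general restrictions concern curvature. The scalar curvature of a closed $G_2$-metric is nonpositive, and on a closed manifold an Einstein closed $G_2$-metric has holonomy contained in $G_2$ \cite{Bryant,CI}. Payne \cite{Payne} extended the second statement to complete manifolds, and he showed that on a closed manifold the Ricci curvature cannot be negative. None of these restrictions is visible at the level of lengths and angles, because Lohkamp proved that metrics with negative Ricci curvature are $C^0$-dense in the space of all metrics \cite{Loh94,Loh95}. They therefore leave open whether closed $G_2$-metrics might be dense as well.

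Our main result is that they form a closed set, in a topology much weaker than $C^0$.

\begin{thm}\label{thm closed}
Let $\vp_j$ be closed $G_2$-structures on $M$ whose metrics converge in $L^{3/2}_{\mathrm{loc}}$ to a smooth Riemannian metric $g$. Then, a subsequence of $\vp_j$ converges in $L^1_{\mathrm{loc}}$ to a smooth closed $G_2$-structure $\vp$ with $g_\vp=g$.
\end{thm}

The $G_2$-structures inducing a given metric and orientation are the sections of an $\bR\mathrm{P}^7$-bundle, and the content of Theorem \ref{thm closed} is that closed forms cannot oscillate in its fibers. The theorem is in the spirit of the Eliashberg--Gromov theorem that symplectomorphisms are $C^0$-closed among diffeomorphisms \cite{Eli,GroPDR}. It may also be compared with Gromov's theorem that lower bounds on scalar curvature pass to $C^0$ limits \cite{GroDirac,Bamler}. For closed $G_2$-metrics the upper bound $R\le0$ passes to limits, which is false for general metrics. The closest earlier work we know is Pindiprolu's study of compactness for the closed $G_2$-structures inducing one fixed metric \cite{Pin}. The $C^0$ stability theorem of Li--Li for the Laplacian flow \cite{LiLi} concerns closeness of the $3$-forms to a torsion-free one.

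Below the exponent $3/2$, all rigidity is lost.

\begin{thm}\label{thm dense}
Suppose $M$ admits a closed $G_2$-structure, and let $1\le p<3/2$. Then, every smooth metric on $M$ is a limit in $L^p_{\mathrm{loc}}$ of closed $G_2$-metrics. If $M$ is closed, the approximating $G_2$-structures may be taken in a single cohomology class.
\end{thm}

Theorem \ref{thm closed} gives obstructions to closed $G_2$-structures which involve no derivatives of the metric. It is open whether $S^7$ admits a closed $G_2$-structure \cite{FF}; see \cite{Kennon} for the related question about exact structures. The first part of the following corollary shows that no such structure has a metric close to the round one.

\begin{cor}\label{cor obstruction}
Let $g$ be a smooth metric on a closed $7$-manifold, with scalar curvature $R$.
\begin{enumerate}
\item If $R>0$ at some point, then some $L^{3/2}$-neighborhood of $g$ contains no closed $G_2$-metric. Closed $G_2$-metrics are nowhere dense among smooth metrics, both in $C^0$ and in $L^{3/2}$.
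\item If $R\geq0$ and $g$ is an $L^{3/2}$ limit of closed $G_2$-metrics, then $\Hol(g)\subseteq G_2$.
\item If $R\ge 0$, then some $L^{3/2}$-neighborhood of $g$ contains no metric of an exact $G_2$-structure.
\end{enumerate}
\end{cor}

We deduce Theorem \ref{thm closed} from an estimate in Euclidean space. Let $\vp_0$ be the standard $G_2$-form on $\bR^7$, and let $K\cong\bR\mathrm{P}^7$ be its orbit under $\mathrm{SO}(7)$. The estimate says that a closed form which is close to $K$ is close to a single point of $K$.

\begin{thm}\label{thm estimate}
There is an absolute constant $C$ with the following property. Let $\vp$ be a closed $3$-form in $L^2(B_1)$, and let $\eps=\|\dist(\vp,K)\|_{L^2(B_1)}$. Then, there exists $\alpha\in K$ such that
\[
\|\vp-\alpha\|^2_{L^2(B_{1/8})}\le C(\eps+\eps^2).
\]
\end{thm}

This is a $G_2$ analogue of the rigidity theorems of John, Reshetnyak, and Friesecke--James--M\"uller for maps whose derivative is close to $\mathrm{SO}(n)$ \cite{John,Res,FJM}. The proof of Friesecke--James--M\"uller uses the fact that an exact solution is harmonic, because its cofactor matrix is divergence free. That route is not available here, since $d\vp=0$ does not imply $d\ast\vp=0$. The rate is also different: the term $\eps$ cannot be replaced by a higher power (Remark \ref{rmk sharp}).

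Our proof uses two algebraic facts about $K$, which hold on all of $K$ and not only near $\vp_0$. First, the linearized scalar curvature of a closed form vanishes, and on $K$ this becomes a uniformly elliptic equation in double divergence form. It gives a doubling inequality, as for the adjoint solutions of Bauman and Fabes--Stroock \cite{Bauman,FS}. Second, a quadratic form which is essentially the Hessian of Hitchin's volume functional \cite{Hitchin} has opposite signs on closed plane waves and on the chords of $K$ from $\vp_0$. By Tartar's compensated compactness \cite{Tartar}, this gives strong convergence in a blow-up argument of the kind used by Evans \cite{Evans}. For Theorem \ref{thm dense}, we concentrate the associative part of $\vp$ near coassociative planes, using the scaling which appears in Donaldson's adiabatic limit \cite{Donaldson}.

Finally, we return to negative Ricci curvature. Payne's obstructions are global. We find that there is also a local one.

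\begin{thm}\label{thm Ricci}
Let $\kappa\in\bR$, and let $g_j$ be closed $G_2$-metrics on $M$ with $\Ric(g_j)\le\kappa g_j$. Suppose $g_j$ converges in $C^0_{\mathrm{loc}}$ to a smooth metric $g$. Then, $\Ric(g)\le\kappa g$. Moreover, $\Ric(g_j)$ is locally uniformly bounded, and the scalar curvature of $g_j$ converges locally uniformly to that of $g$.
\end{thm}

For example, if $\kappa<0$, the flat metric on a ball is a $C^0$ limit of metrics with $\Ric\le\kappa$ by Lohkamp's theorem, but it is not a $C^0$ limit of closed $G_2$-metrics with $\Ric\le\kappa$.

Our obstructions concern metrics and not topology. We do not decide whether $S^7$ has a closed $G_2$-structure, nor whether an Einstein closed $G_2$-structure on a ball must be torsion-free \cite[Remark 12]{Bryant}.

\section{Preliminaries}

\subsection{Preliminaries on $G_2$-structures}

We refer to \cite{Bryant} for background. Manifolds are connected, and $G_2$-structures are smooth unless we say otherwise. A form in $L^1_{\mathrm{loc}}$ is called closed if it is closed as a distribution. We write $B_r$ for the ball of radius $r$ about the origin of $\bR^7$, and $\avg_B$ for the mean over $B$. Our standard forms are
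\begin{align*}
\vp_0&=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356},\\
\psi_0=\ast\vp_0&=e^{4567}+e^{2367}+e^{2345}+e^{1357}-e^{1346}-e^{1256}-e^{1247}.
\end{align*}
Let $\cP=\{A^*\vp_0: A\in\mathrm{GL}^+(7,\bR)\}$, which is an open set of $3$-forms. The metric of $A^*\vp_0$ is $A^TA$. Thus, the forms in $\cP$ with a given metric $g$ make up the compact set $K_g=(\sqrt g\,)^*K$. Since $|\sqrt{g'}-\sqrt g\,|\le C|g'-g|^{1/2}$, every $\alpha\in K_{g'}$ satisfies
\begin{equation}\label{eq distance}
\dist(\alpha,K_g)\le C\big(|g|\,|g'-g|^{1/2}+|g'-g|^{3/2}\big).
\end{equation}

For a symmetric two-tensor $h$, put $i(h)=\sum h_{ab}\,e^a\wedge\iota_{e_b}\vp_0$, so that $i(I)=3\vp_0$. Every $3$-form $Z$ can be written uniquely as
\[
Z=i(h)+\iota_X\psi_0,\qquad\text{and}\qquad |Z|^2=2|h|^2+(\tr h)^2+4|X|^2 .
\]
We write $h(Z)$ and $X(Z)$ for the two components. The tangent space to $K$ at $\vp_0$ is $\{h=0\}$.

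A closed $G_2$-structure has a torsion $2$-form $\tau$, which vanishes exactly when $\vp$ is parallel. It satisfies
\begin{equation}\label{eq torsion}
R=-\tfrac12|\tau|^2,\qquad d^*\tau=0,\qquad d\tau=-i(\Ric)+\tfrac12\ast(\tau\wedge\tau),
\end{equation}
where $i$ is defined using $\vp$. These identities are due to Bryant \cite[Section 4.6]{Bryant}; see \cite[Section 2]{Payne} for this normalization.

The proof of Theorem \ref{thm estimate} is based on the linear map and the quadratic form
\[
\cE(Z)=h-(\tr h)I,\qquad q(Z)=|h|^2-(\tr h)^2-2|X|^2 .
\]
Since the exact constants matter, we compute both of them on the two sets of interest.

\begin{lem}\label{lem wave}
If $\xi\neq0$ and $\xi\wedge Z=0$, then $\cE(Z)(\xi,\xi)=0$ and $q(Z)\ge0$.
\end{lem}
\begin{proof}
Since $G_2$ is transitive on $S^6$, we may take $\xi=e^1$. Write $\vp_0=e^1\wedge\omega+\rho$, where $(\omega,\rho)$ is the standard $\mathrm{SU}(3)$-structure on $e_1^\perp$. Then,
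\[
Z=e^1\wedge(t\omega+\beta_0+\iota_w\rho),
\]
where $t\in\bR$, $\beta_0$ is a primitive $(1,1)$-form, and $w\in e_1^\perp$. We decompose the three terms separately, using the $\mathrm{SU}(3)$ symmetry on each.

First, $e^1\wedge\omega=i(e^1\otimes e^1)$. Next, we may suppose $\beta_0=b_1e^{23}+b_2e^{45}+b_3e^{67}$ with $b_1+b_2+b_3=0$. Then, $e^1\wedge\beta_0=i(k)$ for the trace-free tensor $k=\frac12\,\mathrm{diag}(0,b_1,b_1,b_2,b_2,b_3,b_3)$. Finally, for $w=e_2$ we have $e^1\wedge\iota_w\rho=e^{146}-e^{157}$, which is half the sum of
\begin{align*}
i(e^1\otimes e^2+e^2\otimes e^1)&=e^{146}-e^{157}+e^{245}+e^{267},\\
\iota_{e_3}\psi_0&=e^{146}-e^{157}-e^{245}-e^{267}.
\end{align*}
In general, therefore,
\[
h=t\,e^1\otimes e^1+k+\tfrac12(e^1\otimes w+w\otimes e^1),\qquad |X|=\tfrac12|w|,
\]
with $k$ a trace-free tensor on $e_1^\perp$. Hence $h_{11}=t=\tr h$ and $q(Z)=|k|^2$.
\end{proof}

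\begin{lem}\label{lem chord}
If $\vp_0+Z\in K$, then there is $v\in\bR^7$ with $|v|\le1$ such that
\begin{gather*}
|Z|^2=16|v|^2,\qquad |h|^2=\tfrac{40}9|v|^4,\qquad (\tr h)^2=\tfrac85|h|^2,\\
\cE(Z)=2\big(v\otimes v+|v|^2I\big)=\tfrac12\big(X\otimes X+|X|^2I\big)+O(|h|^2).
\end{gather*}
\end{lem}
\begin{proof}
By \cite[(3.6)]{Bryant}, the elements of $K$ are the forms
\[
(a^2-|v|^2)\vp_0+2a\,\iota_v\psi_0+2\,i(v\otimes v),\qquad a^2+|v|^2=1 .
\]
Thus, $h=2v\otimes v-\frac23|v|^2I$ and $X=2av$. In particular, $\tr h=-\frac83|v|^2$ and $X\otimes X=4(1-|v|^2)\,v\otimes v$. All the formulas follow.
\end{proof}

Lemma \ref{lem wave} has two consequences for closed forms. The second is an instance of Tartar's theorem \cite{Tartar}.

\begin{lem}\label{lem closed forms}
Let $B\subset\bR^7$ be a ball.
\begin{enumerate}
\item If $Z\in L^2(B)$ is a closed $3$-form, then $\partial_a\partial_b\,\cE(Z)_{ab}=0$ as a distribution.
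\item If closed $3$-forms $Y_j$ converge weakly to $0$ in $L^2(B)$, then $\liminf\int\chi^2q(Y_j)\ge0$ for every $\chi\in C^\infty_c(B)$.
\end{enumerate}
\end{lem}
\begin{proof}
The constant coefficient operator $\beta\mapsto\partial_a\partial_b\,\cE(d\beta)_{ab}$ has zero symbol by Lemma \ref{lem wave}, which proves (1).

For (2), write $Y_j=d\beta_j$ near the support of $\chi$, using a bounded linear right inverse $L^2\to H^1$ of $d$ on closed forms. Then, $\beta_j\to0$ strongly in $L^2$, so $d(\chi\beta_j)-\chi Y_j\to0$ in $L^2$. The real and imaginary parts of the Fourier transform of $d(\chi\beta_j)$ at $\xi$ are annihilated by $\xi\,\wedge$. By Plancherel's theorem and Lemma \ref{lem wave}, $\int q(d(\chi\beta_j))\ge0$.
\end{proof}

\section{Proofs of Main Results}

We begin with Theorem \ref{thm estimate}. The first step is the doubling inequality.

\begin{lem}\label{lem doubling}
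Let $Z\in L^2(B_4)$ be closed, and suppose $Z=\hat Z+u$ with $\vp_0+\hat Z\in K$ almost everywhere. Then,
\[
\int_{B_3}|\hat Z|^2\le C\int_{B_1}|\hat Z|^2+C\int_{B_4}|u| .
\]
\end{lem}
\begin{proof}
Let $s=16-|x|^2$ and $f=s^{62}$ on $B_4$. Since $f$ vanishes to high order on $\partial B_4$, Lemma \ref{lem closed forms}(1) gives
\begin{equation}\label{eq test}
\int_{B_4}\langle\cE(\hat Z),\nabla^2f\rangle=-\int_{B_4}\langle\cE(u),\nabla^2f\rangle\le C\int_{B_4}|u| .
\end{equation}
By Lemma \ref{lem chord}, $\cE(\hat Z)(x,x)\ge\frac18|\hat Z|^2|x|^2$ and $\tr\cE(\hat Z)=|\hat Z|^2$. Hence
\[
\langle\cE(\hat Z),\nabla^2f\rangle=124\,s^{60}\big(122\,\cE(\hat Z)(x,x)-s\tr\cE(\hat Z)\big)\ge124\,s^{60}\big(\tfrac{61}4|x|^2-s\big)|\hat Z|^2 .
\]
For $|x|\ge1$ we have $s\le15$, so the last bracket is at least $\frac14$. The integrand on the left of \eqref{eq test} is thus nonnegative outside $B_1$, at least $c|\hat Z|^2$ on $B_3\setminus B_1$ for some $c>0$, and at least $-C|\hat Z|^2$ on $B_1$.
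\end{proof}

The next lemma says that if the oscillation of $\vp$ on a ball is small, then it is controlled by the distance to $K$. It is essential that the hypothesis and the conclusion concern the same ball.

\begin{lem}\label{lem gap}
There are $\eta>0$ and $C_0$ with the following property. For a closed $3$-form $\vp\in L^2(B_4)$, put
\[
E=\min_{\alpha\in K}\ \avg_{B_1}|\vp-\alpha|^2,\qquad \eps=\Big(\avg_{B_4}\dist(\vp,K)^2\Big)^{1/2}.
\]
If $E\le\eta$, then $E\le C_0\eps$.
\end{lem}
\begin{proof}
Suppose not. Then, there are closed forms $\vp_j$ with $0<E_j\to0$ and $\eps_j/E_j\to0$. After rotating $\bR^7$, we may assume that each minimum is attained at $\alpha=\vp_0$. Choosing nearest points of $K$ measurably, we write
\[
Z_j:=\vp_j-\vp_0=\hat Z_j+u_j,\qquad \vp_0+\hat Z_j\in K,\qquad\|u_j\|_{L^2(B_4)}=o(E_j).
\]
Put $W_j=Z_j/\sqrt{E_j}$ and $\hat W_j=\hat Z_j/\sqrt{E_j}$, so that $W_j-\hat W_j\to0$ in $L^2(B_4)$. By Lemma \ref{lem doubling}, $\hat W_j$ is bounded in $L^2(B_3)$. After passing to a subsequence, $W_j$ and $\hat W_j$ converge weakly in $L^2(B_3)$ to a closed form $W$. Lemma \ref{lem chord} gives $|h(\hat W_j)|\le C\sqrt{E_j}\,|\hat W_j|^2$, so $h(\hat W_j)\to0$ in $L^1(B_3)$. Therefore, $W=\iota_X\psi_0$ for a vector field $X\in L^2(B_3)$.

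We claim that the convergence is strong on $B_2$. By Lemma \ref{lem chord}, $(\tr h)^2=\frac85|h|^2$ for $h=h(\hat W_j)$. Since $h(W)=0$,
\[
q(\hat W_j-W)=-\tfrac35|h(\hat W_j)|^2-2|X(\hat W_j)-X|^2 .
\]
The left side differs from $q(W_j-W)$ by a term tending to zero in $L^1(B_3)$. Applying Lemma \ref{lem closed forms}(2) to $W_j-W$, with $\chi=1$ on $B_2$, we find that
\begin{equation}\label{eq strong}
h(\hat W_j)\to0\quad\text{and}\quad X(\hat W_j)\to X\quad\text{in }L^2(B_2).
\end{equation}

Next, we show that $X$ is constant on $B_2$. The equation $dW=0$ says that $\mathcal L_X\psi_0=0$. The stabilizer of $\psi_0$ in $\mathfrak{gl}(7,\bR)$ is $\mathfrak g_2\subset\mathfrak{so}(7)$, so $X$ is a Killing field, and $X=X_0+Tx$ with $T$ skew. To remove $T$, we look at second order. By Lemma \ref{lem chord}, \eqref{eq strong}, and the bound on $u_j$,
\[
\frac{\cE(Z_j)}{E_j}\longrightarrow\tfrac12\big(X\otimes X+|X|^2I\big)\quad\text{in }L^1(B_2).
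\]
Passing to the limit in Lemma \ref{lem closed forms}(1),
\[
0=\partial_a\partial_b\big(X_aX_b+|X|^2\delta_{ab}\big)=-|T|^2+2|T|^2 .
\]
Hence $T=0$, and $W$ is a constant tangent vector to $K$ at $\vp_0$.

Choose $\alpha_j\in K$ with $\alpha_j=\vp_0+\sqrt{E_j}\,W+O(E_j)$. By \eqref{eq strong}, $\avg_{B_1}|\vp_j-\alpha_j|^2=o(E_j)$. This contradicts the definition of $E_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm estimate}]
Since $K$ is bounded, it is enough to treat small $\eps$. By the Hardy--Littlewood maximal inequality, there is an $L^2$-Lebesgue point $x_0\in B_{1/16}$ of $\vp$ such that
\[
\avg_{B_r(x_0)}\dist(\vp,K)^2\le C_1^2\eps^2\qquad\text{for all }0<r\le\tfrac34,
\]
where $C_1$ is an absolute constant. For $0<r\le\frac3{16}$, let
\[
E(r)=\min_{\alpha\in K}\ \avg_{B_r(x_0)}|\vp-\alpha|^2 .
\]
This is a continuous function of $r$, and its limit as $r\to0$ is $\dist(\vp(x_0),K)^2\le C_1^2\eps^2$. We apply Lemma \ref{lem gap} to the closed form whose coefficients are $\vp(x_0+rx)$. It shows that $E(r)$ never lies in the interval $(C_0C_1\eps,\eta]$.

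For small $\eps$, this interval is nonempty and $E(r)<\eta$ for $r$ near zero. By continuity, $E(r)\le C_0C_1\eps$ for all $r\le\frac3{16}$. Since $B_{1/8}\subset B_{3/16}(x_0)$, the theorem follows.
\end{proof}

\begin{rmk}\label{rmk sharp}
If $0\ne T\in\mathfrak g_2$, the form $\vp_0+t\,\iota_{Tx}\psi_0$ is closed. Its distance to $K$ is $O(t^2)$, and its oscillation is of order $t$. So, the power of $\eps$ in Theorem \ref{thm estimate} is optimal. Fixing the orientation is also necessary: $\vp_0$ and its reflection in a hyperplane have the same pullback to that hyperplane, so they glue to a discontinuous closed form inducing the Euclidean metric.
\end{rmk}

To reach the exponent $3/2$, we need a version of the estimate in $L^1$.

\begin{lem}\label{lem L1}
Let $\vp\in L^1(B_2)$ be closed, and suppose $\eps=\int_{B_2}\dist(\vp,K)\le1$. Then, there exists $\alpha\in K$ with $\int_{B_{1/8}}|\vp-\alpha|\le C\eps^{1/6}$.
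\end{lem}
\begin{proof}
Write $\vp=\hat\vp+u$, where $\hat\vp\in K$ and $\|u\|_{L^1(B_2)}=\eps$. Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{3/2}$. Let $\Pi=d^*\Delta^{-1}d$, where $\Delta$ is the Hodge Laplacian of $\bR^7$. This is a Fourier multiplier which is smooth and homogeneous of degree zero, so it is bounded on $L^4$ and of weak type $(1,1)$ \cite{Stein}. Put $w=\Pi(\chi u)$. Since $dw=d(\chi u)$, the form $\hat\vp+w$ is closed on $B_1$.

We have
\[
w=d^*\Delta^{-1}(d\chi\wedge\vp)-\Pi(\chi\hat\vp).
\]
The first term is bounded on $B_{5/4}$, because $d\chi\wedge\vp$ is bounded in $L^1$ and vanishes on $B_{3/2}$. The second is bounded in $L^4$. Thus, $\|w\|_{L^4(B_{5/4})}\le C$. Applying the weak type inequality to mollifications of $\chi u$ and passing to the limit, we also find that $|\{|w|>t\}\cap B_1|\le C\eps/t$ for all $t>0$. For every $\Lambda>0$, these two bounds give
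\[
\int_{B_1}|w|^2\le C\big(\eps\Lambda+\Lambda^{-2}\big).
\]
Taking $\Lambda=\eps^{-1/3}$, we get $\|w\|_{L^2(B_1)}\le C\eps^{1/3}$; if $\eps=0$, then $w=0$. We now apply Theorem \ref{thm estimate} to $\hat\vp+w$, which differs from $\vp$ by at most $C\eps^{1/3}$ in $L^1(B_1)$.
\end{proof}

The following compactness statement does not require the limiting metric to be continuous.

\begin{prop}\label{prop compact}
Let $\Omega\subset\bR^7$ be bounded and open, and let $g\in L^{3/2}(\Omega)$ be positive definite almost everywhere. Let $\vp_j$ be closed $3$-forms such that $\dist(\vp_j,K_g)\to0$ in $L^1(\Omega)$. Then, a subsequence converges in $L^1(\Omega)$ to a closed form $\vp$ with $\vp\in K_g$ almost everywhere.
\end{prop}
\begin{proof}
Since $|\vp_j|\le C|g|^{3/2}+\dist(\vp_j,K_g)$, the sequence is equi-integrable. After passing to a subsequence, $\vp_j\rightharpoonup\vp$ and $|\vp_j-\vp|\rightharpoonup f$ weakly in $L^1(\Omega)$. It is enough to show that $f=0$ almost everywhere.

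Let $x$ be a Lebesgue point of $f$ and $\vp$, and an $L^{3/2}$-Lebesgue point of $g$, at which $g(x)$ is positive definite. By \eqref{eq distance} and the hypothesis,
\[
\lim_{r\to0}\ \limsup_{j\to\infty}\ \avg_{B_r(x)}\dist(\vp_j,K_{g(x)})=0 .
\]
We make a linear change of coordinates taking $g(x)$ to $I$, rescale, and apply Lemma \ref{lem L1}. This gives constant forms $\alpha_{j,r}$ with
\[
\lim_{r\to0}\ \limsup_{j\to\infty}\ \avg_{B_r(x)}|\vp_j-\alpha_{j,r}|=0 .
\]
The same then holds with $\alpha_{j,r}$ replaced by the mean of $\vp_j$ over $B_r(x)$, and this mean converges to the mean of $\vp$ as $j\to\infty$. Since $x$ is a Lebesgue point of $\vp$, we conclude that $\avg_{B_r(x)}f\to0$. Thus, $f(x)=0$.
\end{proof}

\begin{lem}\label{lem smooth}
Let $g$ be a smooth metric on an open subset of $\bR^7$. If $\vp$ is a closed measurable $3$-form with $\vp\in K_g$ almost everywhere, then $\vp$ is smooth.
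\end{lem}
\begin{proof}
In oriented normal coordinates for $g$ at a point $x$, we have $|g-I|\le Cr^2$ on $B_r$, and so $\dist(\vp,K)\le Cr^2$ there. By Theorem \ref{thm estimate}, the mean square oscillation of $\vp$ on $B_{r/8}$ is at most $Cr^2$. The derivative of the change back to the original coordinates is constant up to $O(r)$ on this ball, and $\vp$ is locally bounded. So, the same oscillation bound holds in the original coordinates, on balls of comparable radius, locally uniformly in $x$. By Campanato's criterion, $\vp$ is locally Lipschitz.

Locally, we may now write $\vp=\Phi(x,w(x))$, where $\Phi(x,\cdot)$ is a chart of $K_{g(x)}$ depending smoothly on $x$, and $w$ is a Lipschitz map to $\bR^7$. The equation $d\vp=0$ becomes
\[
A^a(x,w)\,\partial_aw=F(x,w),\qquad A^a=dx^a\wedge\partial_w\Phi,
\]
with $F$ smooth. The symbol $\xi_aA^a$ is injective for real $\xi\neq0$. Indeed, if $\xi\wedge\iota_X\psi_0=0$, then Lemma \ref{lem wave} gives $-2|X|^2\ge0$. Therefore, $w$ is a weak solution of
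\[
\partial_b\big((A^b)^TA^a\partial_aw\big)=\partial_b\big((A^b)^TF\big),
\]
and this system satisfies the Legendre--Hadamard condition. Schauder theory \cite[Chapter III]{Giaquinta} shows that $w\in C^{k,1/2}$ implies $w\in C^{k+1,1/2}$, for each $k\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm closed}]
After passing to a subsequence, all $\vp_j$ induce the same orientation. Let $g_j$ be their metrics. On a relatively compact part of an oriented chart, \eqref{eq distance} and H\"older's inequality give
\[
\|\dist(\vp_j,K_g)\|_{L^1}\le C\Big(\|g\|_{L^{3/2}}\|g_j-g\|_{L^{3/2}}^{1/2}+\|g_j-g\|^{3/2}_{L^{3/2}}\Big)\longrightarrow0 .
\]
By Proposition \ref{prop compact} and a diagonal argument over countably many charts, a subsequence converges in $L^1_{\mathrm{loc}}$ to a closed form inducing $g$ almost everywhere. It is smooth by Lemma \ref{lem smooth}.
\end{proof}

\begin{rmk}
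The same conclusion holds on a closed manifold if $g_j\ge g$ and $\Vol(g_j)\to\Vol(g)$, which is the basic case of the convergence studied in \cite{APS}. Indeed, let $\mu_1\ge\dots\ge\mu_7\ge1$ be the square roots of the eigenvalues of $g_j$ with respect to $g$. Then,
\[
\dist(\vp_j,K_g)\le C(\mu_1\mu_2\mu_3-1)\le C(\mu_1\cdots\mu_7-1),
\]
and the right side tends to zero in $L^1$.
\end{rmk}

\begin{proof}[Proof of Corollary \ref{cor obstruction}]
Suppose $g$ is an $L^{3/2}$ limit of closed $G_2$-metrics $g_{\vp_j}$. By Theorem \ref{thm closed}, $g=g_\vp$ for a closed $G_2$-structure $\vp$ which is a subsequential $L^1$ limit of the $\vp_j$. By \eqref{eq torsion}, $R\le0$, and $\vp$ is parallel if $R\ge0$. This proves (2) and the first statement of (1). Any metric can be given positive scalar curvature at one point by a $C^0$-small conformal change, which proves the second statement. If the $\vp_j$ are exact, then so is $\vp$. A nonzero parallel form on a closed manifold is not exact, and (3) follows.
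\end{proof}

We now turn to Theorem \ref{thm dense}. Fix $1\le p<3/2$. For $\alpha,\alpha'\in\cP$, we write $\alpha\rightsquigarrow\alpha'$ if the following holds. For every bounded open set $U\subset\bR^7$ and every $\delta>0$, there are a $2$-form $\beta\in C_c^\infty(U)$ and an open set $V\subset U$ such that $\vp=\alpha+d\beta$ takes values in $\cP$ and
\[
\vp=\alpha'\ \text{ on }V,\qquad\int_{U\setminus V}\big(1+|g_\vp|^p\big)<\delta .
\]
This relation is reflexive, and it is invariant under pullback by $\mathrm{GL}^+(7,\bR)$, which includes multiplication by positive constants. It is also transitive, since a second modification may be made inside $V$.

\begin{lem}\label{lem spike}
If $0<m<1$, then $\vp_0\rightsquigarrow\vp_0-m\,e^{123}$.
\end{lem}
\begin{proof}
Use coordinates $(x,y)\in\bR^3\times\bR^4$. For $\Lambda>0$, the form $\vp_0+(\Lambda-1)e^{123}$ lies in $\cP$. It is the pullback of $\vp_0$ by a diagonal matrix, and its metric is $\Lambda^{2/3}|dx|^2+\Lambda^{-1/3}|dy|^2$.

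Let $s>0$ be small. Choose a smooth function $\lambda\ge1-m$ on $\bR^3$ such that $\lambda-1$ is compactly supported in $(0,1)^3$ with integral zero, and such that $\lambda=1-m$ on an open set of measure at least $1-s$. Then, $(\lambda-1)e^{123}=d\nu$ for a $2$-form $\nu$ compactly supported in $(0,1)^3$. Choose $\chi\in C_c^\infty((0,1)^4)$ with $0\le\chi\le1$ and $\chi=1$ on an open set of measure at least $1-s$. On the box $Q=(0,1)^3\times(0,L)^4$, consider
\[
\vp=\vp_0+d\big(\chi(y/L)\,\nu\big)=\vp_0+\chi(y/L)(\lambda-1)\,e^{123}+O(1/L).
\]
With $\lambda$ and $\chi$ fixed, take $L$ large. Then, $\vp$ takes values in $\cP$, and $|g_\vp|\le C(1+\lambda^{2/3})$ with $C$ depending only on $m$. Moreover, $\vp=\vp_0-m\,e^{123}$ on an open set $V_0$ with $|Q\setminus V_0|\le2s|Q|$. The mean of $\lambda$ on $Q$ is $1$, so H\"older's inequality gives
\[
\frac1{|Q|}\int_{Q\setminus V_0}\big(1+|g_\vp|^p\big)\le C\big(s+s^{1-2p/3}\big).
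\]
Since $p<3/2$, this tends to zero with $s$.

Finally, we fill $U$, up to a set of arbitrarily small measure, by finitely many disjoint translates of a small dilate $rQ$. On each of them we use the potential $\chi\nu$, with its coefficients composed with the dilation and multiplied by $r$. This does not change the values taken by $\vp$.
\end{proof}

\begin{lem}\label{lem reach}
For every compact set $\mathcal A\subset\cP$, there is $t>0$ such that $t\alpha\rightsquigarrow\alpha'$ for all $\alpha,\alpha'\in\mathcal A$.
\end{lem}
\begin{proof}
Since $G_2$ is transitive on associative planes, Lemma \ref{lem spike} allows us to shrink any one of the seven monomials of $\vp_0$ by any factor in $(0,1]$. The result is the pullback of $\vp_0$ by a positive diagonal matrix, so by invariance we may go on to shrink the others in turn. Hence $\vp_0\rightsquigarrow c\,D^*\vp_0$ whenever $D$ is diagonal with entries in $(0,n]$ and $0<c\le n^{-3}$.

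Let $F_n$ be the set of products of $n$ matrices, each of which is in $G_2$ or is diagonal with entries in $[1/n,n]$. By transitivity and invariance,
\[
\vp_0\rightsquigarrow n^{-3n}A^*\vp_0\qquad\text{for all }A\in F_n .
\]
The union of the $F_n$ is the connected Lie subgroup generated by $G_2$ and the positive diagonal matrices. The trace-free symmetric matrices form an irreducible $G_2$-module, so the Lie algebra of this subgroup contains all symmetric matrices, and hence also their commutators. The union is therefore $\mathrm{GL}^+(7,\bR)$.

The sets $F_n$ are compact and increasing, with $F_n^{-1}=F_n$ and $F_nF_n\subset F_{2n}$. By Baire's theorem, one of them is a neighborhood of the identity, so every compact subset of $\mathrm{GL}^+(7,\bR)$ lies in some $F_n$. Now write $\alpha=A^*\vp_0$ and $\alpha'=(A')^*\vp_0$, where $A$ and $A'$ range over a compact set, and choose $n$ so that $A'A^{-1}\in F_n$ always. Pulling back by $A$, we find that $t=n^{3n}$ works.
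\end{proof}

\begin{proof}[Proof of Theorem \ref{thm dense}]
Let $\vp$ be a closed $G_2$-structure on $M$, and let $g$ be a smooth metric. It is enough to approximate $g$ on a given compact set, which we take to be $M$ when $M$ is closed. Cover this set, up to a null set, by finitely many disjoint open sets, each relatively compact in a chart oriented by $\vp$. On these sets, the values of $\vp$ and of $\vp_g:=(\sqrt g\,)^*\vp_0$ lie in a compact subset of $\cP$. Fix $t$ as in Lemma \ref{lem reach}. The constants below may depend on $t$, but not on $\delta$.

Given a small $\delta>0$, choose finitely many disjoint coordinate balls $B_{r_k}(x_k)$ in these open sets, with $r_k\le\delta^2$, which cover all but measure $\delta$. On each ball, $\vp-\vp(x_k)=d\gamma_k$ with $|\gamma_k|\le Cr_k^2$. Let $\chi_k$ be a cutoff function supported in the ball, equal to $1$ on $U_k=B_{(1-\delta)r_k}(x_k)$, with $|d\chi_k|\le C/(\delta r_k)$. The closed form
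\[
t\Big(\vp-\sum_kd(\chi_k\gamma_k)\Big)
\]
is within $C\delta$ of $t\vp$, so it is a $G_2$-structure. It equals the constant $t\vp(x_k)$ on $U_k$.

We now modify it inside each $U_k$ using $t\vp(x_k)\rightsquigarrow\vp_g(x_k)$, with errors whose sum is less than $\delta$. The result $\vp'$ is a closed $G_2$-structure cohomologous to $t\vp$. On open sets $V_k\subset U_k$, its metric is $g(x_k)=g+O(\delta^2)$. The rest of our compact set has measure at most $C\delta$, and the integral of $|g_{\vp'}|^p$ over it is at most $C\delta$. Letting $\delta\to0$ proves the theorem.
\end{proof}

It remains to prove Theorem \ref{thm Ricci}. The point is that, under an upper Ricci bound, the Ricci tensor is controlled by the torsion, while the torsion is one derivative more regular than the Ricci tensor. We use the following theorem of Anderson \cite[Theorem 3.2]{Anderson}. There is $\eps_0>0$ such that, if $|\Ric|\le1$ on a relatively compact unit ball, and every ball inside it has at least $1-\eps_0$ times the Euclidean volume, then there is a harmonic chart of definite size about the center in which the metric is uniformly positive and bounded in $C^{1,1/2}$. By the equation for the Ricci tensor in harmonic coordinates, the metric is then also bounded in $W^{2,8}$ on a smaller ball.

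\begin{lem}\label{lem harmonic}
Let $g_j$ be closed $G_2$-metrics converging uniformly to a smooth metric $g$ near a point $x$, and suppose $\Ric(g_j)\le\kappa g_j$. If the torsion forms $\tau_j$ are uniformly bounded near $x$, then, on a neighborhood of $x$, we have $\Ric(g)\le\kappa g$, and a subsequence of $R(g_j)$ converges uniformly to $R(g)$.
\end{lem}
\begin{proof}
The tensor $\kappa g_j-\Ric(g_j)$ is nonnegative, and its trace is $7\kappa+\frac12|\tau_j|^2$. Hence
\begin{equation}\label{eq Ricci bound}
|\Ric(g_j)|\le C\big(|\kappa|+|\tau_j|^2\big).
\end{equation}
For large $j$, the metric $g_j$ is as close as we like to a constant metric on a small fixed neighborhood of $x$. So, Anderson's theorem applies after a fixed rescaling. It gives $g_j$-harmonic charts $\Phi_j$ about $x$, defined on a fixed ball of $\bR^7$, such that $\Phi_j^*g_j$ is uniformly positive and bounded in $W^{2,8}$.

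The maps $\Phi_j$ are uniformly bi-Lipschitz. After passing to a subsequence and shrinking the ball, they converge uniformly to a bi-Lipschitz map $\Phi$, and $\Phi_j^*g_j$ converges in $C^1$ and weakly in $W^{2,8}$ to a metric $g'$. The components of $\Phi^{-1}$ are weakly $g$-harmonic, so $\Phi$ is a smooth diffeomorphism onto its image. It locally carries the distance of $g'$ to that of $g$, so $g'=\Phi^*g$. Therefore, $\Phi_j^*\Ric(g_j)$ converges weakly in $L^8$ to $\Phi^*\Ric(g)$, and $\Ric(g)\le\kappa g$.

By \eqref{eq torsion} and \eqref{eq Ricci bound}, $\tau_j$ and $d\tau_j$ are bounded and $d^*\tau_j=0$. Interior elliptic estimates bound $\Phi_j^*\tau_j$ in $W^{1,8}$ on a smaller ball, so a subsequence converges uniformly. Thus, $\Phi_j^*R(g_j)=-\frac12\Phi_j^*|\tau_j|^2$ converges uniformly, necessarily to its weak limit $\Phi^*R(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Ricci}]
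By Lemma \ref{lem harmonic}, applied to every subsequence, and by \eqref{eq Ricci bound}, it is enough to show that $|\tau_j|$ is locally uniformly bounded.

Suppose not. Then, there is a closed coordinate ball $\overline B$ on which, along a subsequence, the maximum of $\dist(y,\partial B)\,|\tau_j(y)|$ tends to infinity. Let it be attained at $x_j$, and put $d_j=\dist(x_j,\partial B)$ and $\lambda_j=|\tau_j(x_j)|$. Then, $d_j\lambda_j\to\infty$, and $|\tau_j|\le2\lambda_j$ on the coordinate ball of radius $d_j/2$ about $x_j$.

Dilate the coordinates by $\lambda_j$ about $x_j$, and multiply the $G_2$-structure by $\lambda_j^3$. We obtain closed $G_2$-structures on balls exhausting $\bR^7$, with
\[
|\tau|\le2,\qquad |\tau(0)|=1,\qquad\Ric\le\kappa\lambda_j^{-2}\le1
\]
for large $j$. After passing to a subsequence, their metrics converge locally uniformly to a constant metric. By Lemma \ref{lem harmonic}, a subsequence of their scalar curvatures tends to zero at the origin. But each of these scalar curvatures equals $-\frac12$ there, which is a contradiction.
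\end{proof}

\end{document}
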